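\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\opt}{\mbox{\textsc{Opt}}}
\newcommand{\test}{\mathrm{Test}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The Sorting Buffer Problem has a\\ Quasi-Polynomial Time Approximation Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the offline sorting buffer problem, a sequence of $n$ colored items is
reordered in a buffer of size $k$ on its way to a server, which pays for every
change of color. The problem is NP-hard. A constant factor approximation is
known for uniform costs, and only super-constant factors are known when the
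cost depends on the color. Chan, Megow, van Stee, and Sitters asked in 2010
whether the problem is APX-hard.

We give a $(1+\eps)$-approximation that runs in quasi-polynomial time, for
every buffer size and arbitrary color-dependent costs, without enlarging the
buffer. Thus the problem is not APX-hard unless NP has quasi-polynomial time
algorithms. We also strengthen the NP-hardness theorem: the problem is APX-hard
if the input is run-length encoded, and with the usual encoding it has no
efficient polynomial time approximation scheme under Gap-ETH. For the
maximization variant we give a polynomial time approximation scheme.
\end{abstract}

\section{Introduction}

An instance of the \emph{sorting buffer} problem consists of a sequence
$\sigma$ of colored items $1,\dots,n$ and a buffer size $k$. The items enter the
buffer in this order, and any item in the buffer may be sent to the server next.
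An output order $i_1,\dots,i_n$ can therefore be realized exactly when
$i_j\le j+k-1$ for all $j$. We call such an order a \emph{schedule}. Each color
$c$ has a weight $w(c)>0$, and a schedule pays $w(c)$ for every maximal block of
consecutive items of color $c$. The minimum cost of a schedule is denoted by
$\opt$. The costs are \emph{uniform} if all weights are one.

The model describes the batching of jobs with setup costs when there is little
room to hold jobs back. The standard example is a paint shop in a car plant.
Further applications in computer systems are described in~\cite{RSW,AR13}.

\subsection{Previous work}

The problem, also called \emph{reordering buffer management}, was introduced in
the online setting by R\"acke, Sohler, and Westermann~\cite{RSW}. Englert and
Westermann~\cite{EW} studied non-uniform costs.

Chan, Megow, van Stee, and Sitters~\cite{CMSS} and, independently, Asahiro,
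Kawahara, and Miyano~\cite{AKM} proved that the offline problem with uniform
costs is NP-hard. It can be solved exactly in time $n^{O(k)}$ by dynamic
programming; see~\cite{KP,CMSS}. Chan et al.\ asked for a constant factor
approximation and asked whether the problem is APX-hard. Avigdor-Elgrabli and
Rabani~\cite{AR13} answered the first question for uniform costs, and Im and
Moseley~\cite{IM14} lowered the constant to about $66$. For non-uniform costs,
the best ratio we know of is $O(\log\log\log k\gamma)$, where $\gamma$ is the
ratio of the largest to the smallest weight~\cite{IM15}. All these approximation
algorithms run in polynomial time. We are not aware of better ratios in
quasi-polynomial time, or of an answer to the second question.

In the \emph{maximization variant}, the objective is the total weight of all
items minus the cost of the schedule. Kohrt and Pruhs~\cite{KP} obtained ratio
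$20$. Bar-Yehuda and Laserson~\cite{BL} obtained ratio $9$, allowing non-uniform
costs and also items of different sizes.

\subsection{Our results}

Our main result is a deterministic $(1+\eps)$-approximation with running time
$2^{(\log n/\eps)^{O(1/\eps)}}$, up to a factor polynomial in the input size. It
works for all $k$ and all weights. Consequently the problem is not APX-hard
unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$. For uniform
costs, $\log n$ can be replaced by $\log k$ in the exponent. The scheme is then
polynomial whenever $\log k=(\log n)^{o(1)}$. We do not obtain a polynomial time
approximation scheme (PTAS) for all $k$.

We complement this with a reduction that trades the length of the instance
against the size of the gap. One end of the trade-off is the NP-hardness theorem
of~\cite{CMSS}. The other end shows that the problem is APX-hard when repeated
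items are encoded by a count in binary. The range in between shows that, under
Gap-ETH, a $(1+\eps)$-approximation needs time
$n^{\Omega(1/(\eps\log(1/\eps)))}$.

Finally, we give a PTAS for the maximization variant with arbitrary weights and,
as everywhere in this paper, items of unit size.

Several of our tools come from work on unsplittable flow on a path. Recursive
subdivision with rounding inside size classes underlies the quasi-polynomial
schemes of Bansal et al.~\cite{BCES} and H\"ohn et al.~\cite{HMW}. Creating slack
at a small loss in the objective is the theme of~\cite{GMWZ}. The rounding in
Section~\ref{sec:max} follows C\u{a}linescu et al.~\cite{CCKR}. We also use the
shifting technique~\cite{Baker,HM}. The additional difficulty here is that the
intervals in which items occupy the buffer are not given. Each time a color is
served, one interval ends and the size of the next one is affected, so the
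decisions for a color form a long chain. Our main step is to cut these chains at
places that can be recognized from very little information.

\paragraph{Organization.} Section~\ref{sec:dp} contains the approximation scheme,
Section~\ref{sec:hard} the hardness results, and Section~\ref{sec:max} the
maximization variant. Section~\ref{sec:open} lists what remains open.

\section{Dynamic programming}\label{sec:dp}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2]$, a schedule of cost at most $(1+\eps)\opt$ for the
sorting buffer problem with arbitrary positive weights can be computed
deterministically in time $2^{(\log n/\eps)^{O(1/\eps)}}$ times a polynomial in
the input size.
\end{theorem}

It suffices to prove the ratio $1+O(\eps)$. We assume that $K=1/\eps$ is an
integer and that $\sigma$ has at least two colors. Colors that do not occur in
$\sigma$ are ignored.

A dynamic program cannot afford to remember the contents of the buffer. Ours
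guesses, for a hierarchy of time intervals, a short description of a set of
colors that it promises to serve in each interval. It decides about any other
visit to a color well in advance and on a coarse grid. In this way it can assign
to each item a time by which the item will have left the buffer. It then forgets
the item and keeps only a counter for that time.

\subsection{Timetables}

Throughout the paper let $\kappa=k-1$. A \emph{timetable} is a finite sequence of
steps. The items arrive in their given order, at most one per step, and each step
has one color or none. A \emph{run} is a maximal interval of steps with the same
color $c$, and it costs $w(c)$. An item is \emph{served} in the first step of its
color that is not before its arrival. It \emph{waits} in step $t$ if it arrives
by step $t$ and is served after step $t$. A timetable is \emph{feasible} if all
items are served and at most $\kappa$ items wait in any step.

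\begin{lemma}\label{lem:time}
A feasible timetable yields a schedule of no larger cost. Conversely, there is a
feasible timetable of cost $\opt$ with $T=n^2+n$ steps and at most $n$ runs, in
which item $i$ arrives in step $in$ and every step has a color.
\end{lemma}

\begin{proof}
Output the items in the order in which they are served, breaking ties by arrival.
At least $i-1-\kappa$ items are served before item $i$ arrives. Hence its position
$j$ in the output satisfies $i\le j+\kappa$.

For the converse take an optimal schedule $i_1,\dots,i_n$. Put $s_0=0$ and
$s_j=\max\{s_{j-1}+1,\,i_jn\}$, so that $s_n\le T$. Give the steps in
$(s_{j-1},s_j]$ the color of $i_j$, and extend the last run to $T$. By induction
$s_j\le(j+\kappa)n$. Thus at least $i-\kappa$ items are served by step $in$.
\end{proof}

In the proof of Theorem~\ref{thm:main} we use these $T$ steps and identify each
item with its arrival step. We write $a_c(s,t)$ for the number of items of color
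$c$ in $(s,t]$.

Scale the largest weight to $1$, and raise all weights below $\eps/n$ to
$\eps/n$. This adds at most $\eps\le\eps\,\opt$ to the cost of any schedule. Let
\[
L=\lceil\log_2(n/\eps)\rceil+1,\qquad B=80KL^3,\qquad \Delta=2BL+1 .
\]
We partition the colors into at most $L$ \emph{classes} such that the weights in
a class differ by a factor of at most two.

\subsection{Certificates}

We consider rooted trees of depth at most $L$ in which each node has at most
$\Delta$ children. Each node $J$ is a nonempty interval of steps $(s(J),e(J)]$.
The root is $(0,T]$, and the children of a node partition it. Every node $J$
other than the root has a \emph{label}. For each class, the label contains a list
of at most $B$ colors and $L$ times $p_0,\dots,p_{L-1}\in[s(J),e(J)]$.

All colors are \emph{heavy} in the root. A color $c$ is heavy in another node $J$
if it is heavy in the parent of $J$ and, in the part of the label that belongs to
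its class,
\begin{equation}\label{eq:heavy}
c\text{ is listed}\qquad\text{or}\qquad a_c(s(J),p_i)\ge2^i\ \text{ for some }i.
\end{equation}
Otherwise $c$ is \emph{light} in $J$.

Given an \emph{offset} $\omega\in\{0,\dots,K-1\}$, a node is \emph{special} if it
is the root, or a leaf, or has depth congruent to $\omega$ modulo $K$. The
\emph{cuts} of a color $c$ are the left ends of the special nodes in which $c$ is
heavy. They divide $(0,T]$ into the \emph{segments} of $c$. If $S=(x,x']$ is a
segment with $x'<T$, its \emph{successor} is the highest special node with left
end $x'$ in which $c$ is heavy. Since any two nodes are nested or disjoint, we
have the following.

\begin{observation}\label{obs:cut}
A cut of $c$ strictly between $s(J)$ and $e(J)$ is the left end of a proper
descendant of $J$ in which $c$ is heavy. In particular, if $c$ is heavy in no
child of $J$, then $J$ lies in one segment of $c$.
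\end{observation}

A node is \emph{visible} from a leaf $\lambda$ if it lies between $0$ and $K+1$
levels below some node on the path from the root to $\lambda$. It is visible from
a segment if it is visible from the first leaf of that segment.

\begin{lemma}\label{lem:visible}
Let $S$ be a segment of $c$, and let $J$ be a node other than the root. Then $J$
and its children are visible from $S$ if
\begin{enumerate}
\item[(a)] $J$ intersects $S$ and $c$ is heavy in the parent of $J$, or
\item[(b)] $J$ is the successor of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S=(x,x']$, and let $P$ be the lowest special proper ancestor of $J$. Then
$J$ is at most $K$ levels below $P$. The color $c$ is heavy in $P$, so $s(P)$ is
a cut. We have $s(P)<x'$, in case~(a) because $s(J)<x'$, and in case~(b) because
the successor was chosen highest. Hence $s(P)\le x<e(J)\le e(P)$, and $P$
contains the first leaf of $S$.
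\end{proof}

A \emph{plan} for a segment $S$ of $c$ is a set $F(c,S)$ of endpoints of nodes
visible from $S$. An element $z$ of the plan, called a \emph{flush}, means that
$c$ is served immediately after step $z$. The \emph{release time} $\tau(u)$ of an
item $u\in S$ of color $c$ is the smallest of the following numbers, or $\infty$
if there is none:
\begin{enumerate}
\item[(R1)] $z+1$, where $z\in F(c,S)$ and $z\ge u$;
\item[(R2)] $e(M)+1$, where $M$ is visible from $S$, $c$ is heavy in $M$, and
$s(M)\ge u$;
\item[(R3)] $e(M)$, where $M$ is a leaf visible from $S$, $c$ is heavy in $M$, and
$e(M)\ge u$.
\end{enumerate}
Note that $\tau(u)\ge u$, and that $\tau(u)$ does not depend on any other plan.

\begin{definition}
A \emph{certificate} consists of a labeled tree, an offset, and a plan for every
segment of every color, such that:
\begin{enumerate}
\item[(C1)] At most one color is heavy in each leaf.
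\item[(C2)] If $c$ is heavy in a non-leaf node $M$ but in none of its children,
then the plan of the segment of $c$ containing $M$ has a flush in $[s(M),e(M)]$.
\item[(C3)] All release times are finite. For every right end $t$ of a leaf, at
most $\kappa$ items $u$ satisfy $u\le t<\tau(u)$.
\end{enumerate}
The certificate pays $w(c)$ for each leaf in which $c$ is heavy and for each
flush in each plan of $c$.
\end{definition}

\begin{lemma}\label{lem:sound}
A certificate yields a feasible timetable of no larger cost.
\end{lemma}

\begin{proof}
Give the steps of each leaf the color that is heavy in it, if there is one. For
each flush $z$ of a color $c$, insert a step of color $c$ after step $z$. The
original steps keep their numbers. The cost is at most that of the certificate.

Every item $u$ is served by step $\tau(u)$, where $T+1$ stands for the end of the
timetable. This is clear for (R1) and (R3). For (R2), descend from $M$ through
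nodes in which $c$ is heavy for as long as possible. We reach either a leaf of
color $c$ or a node to which (C2) applies. In both cases a step of color $c$ lies
after step $s(M)$ and before step $e(M)+1$.

By (C3), at most $\kappa$ items wait in the last step of each leaf. The steps of
a leaf are consecutive and are all colored alike, so the number of waiting items
does not decrease from its first step to its last. In an inserted step this
number does not increase. Hence it never exceeds $\kappa$.
\end{proof}

\begin{lemma}\label{lem:find}
A cheapest certificate can be found within the time bound of
Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
We describe a nondeterministic procedure with read-only access to the input and
a small working memory. It guesses the offset and then generates the leaves from
left to right. For the current leaf $\lambda=(x,e]$ it does the following.
\begin{enumerate}
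\item Discard the stored nodes that are not visible from $\lambda$. Guess the
newly visible nodes, their labels, and which of them are leaves. Check (C1), and
pay for $\lambda$ if a color is heavy in it.
\item For each color $c$ in turn, test whether $x$ is a cut of $c$. If so,
determine the segment $S$ starting at $x$, guess its plan, pay for it, and check
(C2) for the nodes in $S$. For each item $u\in S$ of color $c$, compute $\tau(u)$,
reject if it is infinite, and increment a counter for the time $\tau(u)$. Then
forget the plan.
\item Add all counters for times at most $e$ to a running total and delete them.
Check that the number of items in $(0,e]$ exceeds this total by at most $\kappa$.
\end{enumerate}
All ancestors of a visible node are visible, so the procedure can determine
which colors are heavy in it. The end of $S$ is the smallest cut after $x$ given
by a visible node, or $T$ if there is none, by Lemma~\ref{lem:visible}(b). The
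nodes needed for (C2) are visible by Lemma~\ref{lem:visible}(a). Every item with
$\tau(u)\le e$ lies in a segment that has been processed, so Step~3 checks (C3).

A node that is visible from $\lambda$ and ends after $e$ is also visible from the
next leaf, and all newly visible nodes lie to the right of $e$. Therefore no node
is guessed twice, and the guesses form one tree. The accepting computations thus
correspond to the certificates, with the same costs. For the same reason, each
counter in use belongs to a time $z$ or $z+1$, where $z$ is an endpoint of a
currently visible node.

At most $(L+1)\Delta^{K+2}$ nodes are visible at once, and a node with its label
takes $O(LB\log n)$ bits. The working memory therefore has
$(\log n/\eps)^{O(1/\eps)}$ bits. We build the graph of all memory configurations,
use the payments as arc lengths, and compute a shortest accepting path.
\end{proof}

\subsection{A certificate of nearly optimal cost}

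\begin{lemma}\label{lem:exists}
There is a certificate of cost at most $(1+2\eps)\opt$.
\end{lemma}

\begin{proof}
Fix the optimal timetable from Lemma~\ref{lem:time}. In this proof, runs and
waiting always refer to this timetable.

\medskip\noindent\textbf{The tree and its labels.}
We work from the root down. Every node is a union of consecutive runs, and the
leaves are the single runs. Consider a node $J=(s,e]$ and a class with $\mu$ runs
in $J$. We define the part of the label for this class and a set of division
points.

If $\mu\le B$, the class is \emph{sparse} in $J$. We list its colors that have a
run in $J$ and set all $p_i=s$. Both ends of each of these runs are division
points.

If $\mu>B$, the class is \emph{dense} in $J$. Put
\[
\rho=\lceil\mu/B\rceil\le2\mu/B,\qquad r=5L\rho .
\]
The right end of every $\rho$-th run of the class in $J$ is a division point. If
$J$ is not the root, call a color of the class \emph{idle} in $J$ if it is heavy
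in the parent of $J$ and has no run in $J$. For $i=0,\dots,L-1$, let $t_i$ be the
first right end of a run in $J$ such that at least $r$ idle colors satisfy
$a_c(s,t_i)\ge2^i$. If $t_i$ exists, we make it a division point and let $p_i$ be
the left end of the run ending at $t_i$. We also list the color of this run, if
it belongs to the class. If $t_i$ does not exist, we set $p_i=e$. In both cases,
\begin{equation}\label{eq:few}
\text{fewer than $r$ idle colors satisfy } a_c(s,p_i)\ge2^i .
\end{equation}

Unless $J$ is a single run, its children are obtained by splitting it at the
division points of all classes. Each class contributes at most $2B$ points, so
there are at most $\Delta$ children. Each run of a sparse class is itself a
child. A dense class has at most $\rho\le\mu/2$ runs in each child. Hence all
classes are sparse at depth $\lceil\log_2n\rceil$, and the tree has depth at most
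$L$. Condition (C1) holds because only the color of a leaf can be heavy in it.

Let $R$ be a run whose color $c$ is light in the leaf $R$. The \emph{home} of $R$
is the highest node containing $R$ in which $c$ is light. The class of $c$ is
dense in the home, since otherwise $c$ would be listed and heavy. In particular,
the home is not a leaf. It lies in one segment of $c$ by
Observation~\ref{obs:cut}.

\medskip\noindent\textbf{The plans.}
There are five kinds of flushes. The first two imitate the optimal timetable
with a small delay. The third keeps promises that the optimal timetable does not
keep. The last two make room for the delayed items.
\begin{enumerate}
\item[(F1)] Let $R$ be a run of $c$ with home $J$, and let $Y$ be the child of $J$
containing $R$. Put $e(Y)$ into the plan of the segment of $c$ containing $J$.
\item[(F2)] Let $S$ be a segment of $c$ with successor $J$. If the first run of
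$c$ in $J$ lies in a child $Y$ of $J$ in which $c$ is light, put $e(Y)$ into the
plan of $S$.
\item[(F3)] If $c$ is heavy in $J$ and has no run in $J$, put $s(J)$ into the plan
of each segment $(x,x']$ of $c$ with $x\le s(J)\le x'$.
\end{enumerate}
For each node $J=(s,e]$ other than the root, and each class dense in $J$, we add
the following.
\begin{enumerate}
\item[(F4)] For each $i$ for which $t_i$ exists, choose $r$ idle colors with
$a_c(s,t_i)\ge2^i$. For each of them, put $t_i$ into the plan of its segment
containing step $t_i$.
\item[(F5)] If $s>0$, consider the colors $c$ of the class that are heavy in the
parent of $J$ and have a run in $J$. Let $S_c$ be the segment of $c$ containing
step $s$. Let $y_c$ be the number of items of color $c$ in $S_c$ that wait in step
$s$. For each $i$, among the colors with $2^i\le y_c<2^{i+1}$, choose the $r$
whose first runs in $J$ are latest, or all of them if there are fewer. For each
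chosen color $c$, put $s$ into the plan of $S_c$.
\end{enumerate}
By Lemma~\ref{lem:visible}, each of these times is an endpoint of a node visible
from the segment that receives it. Part~(b) covers (F2), and it covers (F3) and
(F5) when $s(J)$ is the right end of the segment. Part~(a) covers all other cases.

To verify (C2), let $c$ be heavy in a non-leaf node $M$ and light in all its
children. If $c$ has no run in $M$, then (F3) provides the flush. Otherwise a run
of $c$ in $M$ has a child of $M$ as its home, and (F1) provides it.

\medskip\noindent\textbf{The cost.}
The heavy leaves and (F1) pay at most once for each run, so together they cost at
most $\opt$. Charge a flush of type (F2) to the first run of $c$ in $J$. The home
of this run is $Y$, and the parent of $Y$ has depth congruent to $\omega$ modulo
$K$. Hence a run is charged at most once, and for only one value of $\omega$. The
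tree and the homes do not depend on $\omega$. So we can choose $\omega$ such that
(F2) costs at most $\opt/K=\eps\,\opt$.

Flushes of type (F3) occur only for idle colors of dense classes. Idle colors are
not listed, so by \eqref{eq:heavy} and \eqref{eq:few} at most $Lr$ of them are
heavy in $J$. For one node and one dense class, (F3)--(F5) therefore create at most
\[
2Lr+Lr+Lr=20L^2\rho\le40L^2\mu/B
\]
flushes. Their cost is at most $80L^2/B=\eps/L$ times the cost of the $\mu$ runs of
the class in $J$. Each run lies in at most $L$ nodes other than the root, so
(F3)--(F5) cost at most $\eps\,\opt$ in total.

\medskip\noindent\textbf{Late items.}
It remains to prove (C3). Let $R(u)$ be the run that serves item $u$, and fix the
right end $t$ of a leaf. Then $u$ waits in step $t$ if and only if
$u\le t<e(R(u))$. Call $u$
\[
\text{\emph{late} if }\ e(R(u))\le t<\tau(u),\qquad
\text{\emph{early} if }\ \tau(u)\le t<e(R(u)).
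\]
The number of items counted in (C3) equals the number of waiting items, plus the
number of late items, minus the number of early items. It suffices to show that
each class has at least as many early items as late ones.

Let $u$ be an item of color $c$ in the segment $S=(x,x']$, and let $R=R(u)$.

\emph{Case 1: $R\subseteq S$.} If $c$ is heavy in $R$, then $s(R)$ is a cut. So $R$
is the first leaf of $S$, and $\tau(u)\le e(R)$ by (R3). Otherwise let $J$ be the
home of $R$ and $Y$ its child containing $R$. Then $\tau(u)\le e(Y)+1$ by (F1).

\emph{Case 2: $R$ lies after $S$.} Let $J$ be the successor of $S$. If $c$ has no
run in $J$, then $\tau(u)\le x'+1\le e(R)$ by (F3). Otherwise $R$ is the first run
of $c$ in $J$. If the class of $c$ is sparse in $J$, then $R$ is $J$ or a child of
$J$, and $c$ is heavy in $R$. In this case $\tau(u)\le e(R)$ by (R3). If the class
is dense, let $Y$ be the child of $J$ containing $R$. Then $\tau(u)\le e(Y)+1$, by
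(R2) if $c$ is heavy in $Y$ and by (F2) if it is light.

In particular, all release times are finite. If $u$ is late, the two cases give a
node $J$ other than the root, in which the class of $c$ is dense, and a child $Y$
of $J$ that contains both $R$ and $t$. We assign $u$ to $J$. We call it \emph{old}
if $u\le s(J)$ and \emph{new} otherwise. New items arise only in Case~1.

\medskip\noindent\textbf{Early items.}
Fix a class that has late items. At most $L$ nodes other than the root contain
$t$. So the late items of the class fall into at most $2L$ groups, according to
their node and to whether they are old or new. We show that the class has at
least $2L$ times as many early items as any one group has members. Let $J=(s,e]$
be the node of a nonempty group, and let $Y$ be its child containing $t$. The group
has at most $\rho$ colors, since each of them has a run in $Y$.

\emph{Old items.} Each item of color $c$ in the group is one of the $y_c$ items
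counted in (F5), and the first run of $c$ in $J$ lies in $Y$. The color $c$ was not
chosen in (F5), since otherwise these items would be released by $s+1\le t$. Take
the color $c$ of the group with the largest $y_c$, and let
$2^i\le y_c<2^{i+1}$. The group has at most $\rho2^{i+1}$ items. For this $i$,
rule (F5) chose $r$ colors whose first runs in $J$ come after that of $c$. At most
$\rho$ of these runs lie in $Y$, and the others lie after $Y$. Each color of the
latter kind has at least $2^i$ items that are released by $s+1$ and still wait in
step $t$. The number of early items is therefore at least
\[
(r-\rho)2^i\ge4L\rho2^i=2L\cdot\rho2^{i+1}.
\]

\emph{New items.} For a color $c$ of the group, let $z_c\le t$ be the right end of
its last run in $Y$ that ends by $t$. The group has at most $a_c(s,z_c)$ items of
color $c$. Take the color $c$ for which $a_c(s,z_c)$ is largest, and let
$2^i\le a_c(s,z_c)<2^{i+1}$. Again the group has at most $\rho2^{i+1}$ items.

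Since $J$ is the home of a run of $c$, the color $c$ is heavy in the parent of $J$
and violates \eqref{eq:heavy}. So $a_c(s,p_i)<2^i$, which implies $p_i<z_c\le e$.
Hence $t_i$ exists and $t_i\le z_c$. Moreover $t_i\ne z_c$, because $c$ is not
listed. Thus $t_i<t$.

Now let $c'$ be one of the $r$ idle colors chosen for $i$ in (F4), and let $u'$ be
an item of $c'$ in $(s,t_i]$. If the segment of $u'$ contains $t_i$, then
$\tau(u')\le t_i+1$ by (F4). Otherwise this segment ends at a cut strictly between
$s$ and $t_i$. By Observation~\ref{obs:cut}, the cut is the left end of a
descendant of $J$ in which $c'$ is heavy. As $c'$ has no run there, (F3) puts the
cut into the plan, and again $\tau(u')\le t_i+1$. So $u'$ is released by $t$, and
it still waits in step $t$ because $c'$ is idle. The number of early items is at
least $r2^i\ge2L\cdot\rho2^{i+1}$. This proves (C3).
\end{proof}

Theorem~\ref{thm:main} follows. We compute a cheapest certificate by
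Lemma~\ref{lem:find}, bound its cost by Lemma~\ref{lem:exists}, and turn it into a
schedule by Lemmas~\ref{lem:sound} and~\ref{lem:time}.

\begin{corollary}\label{cor:k}
For uniform costs and $k\ge2$, a $(1+\eps)$-approximation can be computed in time
$n^{O(1)}\,2^{(\log k/\eps)^{O(1/\eps)}}$.
\end{corollary}

\begin{proof}
Let $b=\lceil k/\eps\rceil$. After every $b$-th run of an optimal timetable, insert
at most $\kappa$ runs that serve all waiting items. This splits $\sigma$ into
pieces whose optimal costs are at most $b+k$ each and sum to at most
$(1+\eps)\opt$.

Call a maximal monochromatic substring a \emph{stretch}. In the timetable of a
piece, at most $\kappa(b+k)$ items ever wait. Deleting them leaves at most $b+k$
stretches. So a piece has at most $N=(2\kappa+1)(b+k)$ stretches.

Shortening a longer stretch to $k$ items does not change the optimum. Deleting
items clearly preserves feasibility. Conversely, in a feasible timetable for the
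shortened sequence, some step between the first and the last arrival of the
stretch, inclusive, has its color. After this step we insert new steps of the same
color, in which all remaining items of the original stretch arrive.

We apply Theorem~\ref{thm:main} to the shortened version of every substring of
$\sigma$ with at most $N$ stretches. Each has $O(k^3/\eps)$ items. A shortest path
computation then finds the cheapest way to concatenate the resulting schedules.
The ratio is at most $(1+\eps)^2$, and we rescale $\eps$.
\end{proof}

\section{Complexity}\label{sec:hard}

In this section the costs are uniform. We write $c^m$ for $m$ consecutive items of
color $c$. The \emph{run-length encoding} of an instance lists such blocks, with
$m$ and $k$ written in binary.

Consider formulas with $q$ clauses of three literals each, repetitions allowed, in
which each variable occurs at most $d$ times. The \emph{gap problem} is to
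distinguish satisfiable formulas from those in which every assignment violates at
least $\eta q$ clauses. It is NP-hard for some constants $d$ and
$\eta>0$~\cite{ALMSS,PY}. Gap-ETH~\cite{Dinur,MR}, together with the linear-size
reduction to bounded occurrence in~\cite{PY}, gives constants $d$ and
$\eta,\delta>0$ for which it cannot be solved in time $O(2^{\delta q})$.

\begin{theorem}\label{thm:hard}
The following hold for the sorting buffer problem with uniform costs.
\begin{enumerate}
\item[(a)] For some constant $\eps_0>0$, it is NP-hard to approximate $\opt$ within
$1+\eps_0$ on run-length encoded instances.
\item[(b)] Under Gap-ETH there is a constant $\alpha>0$ such that, for every
sufficiently small fixed $\eps>0$, no $(1+\eps)$-approximation runs in time
$O(n^{\alpha/(\eps\log(1/\eps))})$. In particular, no approximation scheme runs in
time $f(\eps)\,n^{O(1)}$.
\end{enumerate}
\end{theorem}

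\begin{proof}
Take a formula as above and an integer $h$ with $1\le h\le q$. Divide the clauses
$1,\dots,q$ into \emph{groups} of $h$ consecutive clauses, the last possibly
smaller. Put
\[
y_j=(4h)^{\lfloor(j-1)/h\rfloor},\qquad Y=3\sum_{j=1}^qy_j,\qquad P=Y+1,\qquad
\kappa=dP+Y .
\]
For $0\le b\le\kappa$ let
\[
\test(b)=u^{\kappa-b}\,v^{\kappa+1}\,u ,
\]
where each test has its own two colors $u$ and $v$. Long blocks of a new color
also serve as separators in~\cite{CMSS}. The \emph{critical step} of a test is the
step in which its last $v$ arrives. A feasible timetable \emph{passes} the test if
$u$ and $v$ have one run each.

\begin{observation}\label{obs:test}
The critical step of a passed test has color $v$, and at most $b$ items of colors
other than $u$ wait in it.
\end{observation}

Indeed, the run of $v$ cannot end before the critical step. It cannot start after
it, as $\kappa+1$ items would then wait. The run of $u$ serves the last $u$ and so
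comes later. Thus $\kappa-b$ items of color $u$ wait in the critical step.

Each occurrence $o$ of a variable has two colors $o^+$ and $o^-$. If the literal is
positive, $o^+$ is its \emph{true color} and $o^-$ its \emph{false color}. For a
negative literal the roles are exchanged. Put $y(o)=y_j$ if $o$ is in clause $j$.
With variables $x_1,x_2,\dots$, the input is
\[
\sigma=\beta_{x_1}\beta_{x_2}\cdots\ \gamma_q\gamma_{q-1}\cdots\gamma_1 .
\]
\begin{itemize}
\item[$\beta_x$] If $x$ has occurrences $o_1,\dots,o_m$, then $\beta_x$ is the
concatenation
\[
\prod_{i=1}^m(o_i^+)^{P}\ \
\prod_{i=1}^m\Bigl[(o_i^-)^{mP}\ \test(mP+Y)\ (o_i^-)^{y(o_i)}\Bigr]\ \
\prod_{i=1}^m(o_i^+)^{y(o_i)},
\]
followed by $4m$ \emph{closing} tests $\test(Y)$. The first block of an occurrence
color is its \emph{head}, and the second is its \emph{tail}.
\item[$\gamma_j$] consists of one item of each of the three true colors of clause
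$j$, then $\test\bigl(3\sum_{i<j}y_i+2y_j\bigr)$, and then one item of each of the
three false colors.
\end{itemize}
There are $6q$ occurrence colors and $16q$ tests. Allow two runs for each
occurrence color and one for each test color, which is $44q$ runs in total. The
run-length encoding can be computed in polynomial time, and
$n\le q^{O(1)}(4h)^{q/h}$.

Suppose first that the formula has a satisfying assignment. If $x$ is true, serve
the heads of the colors $o_i^+$ on arrival and let their tails wait. Serve the head
of each $o_i^-$ together with its tail, when the tail arrives. If $x$ is false,
exchange the roles of $o_i^+$ and $o_i^-$. In both cases at most $mP$ head items
wait at any time, none waits during the closing tests, and each occurrence leaves
exactly one tail behind. These tails have $Y$ items in total. Serve the last item
of each occurrence color on arrival. At the test of clause $j$, the waiting tails
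are those of the clauses $i<j$ and those of at most two false literals of clause
$j$. Hence every test can be passed, and $\opt\le44q$.

For the other direction, take a feasible timetable of cost $44q+z$. Call a color
\emph{excessive} if it has more runs than allowed, and let $E$ be the number of
such colors. Suppose an occurrence color of $x$ has only one run. This run serves
its last item, so it starts after the critical step of any passed closing test of
$\beta_x$. Its head has more than $Y$ items, so by Observation~\ref{obs:test} none
of these $4m$ tests is passed. Thus the at most $2m$ runs saved on the colors of
$x$ come with at least $4m$ excessive colors. It follows that $z\ge E/2$.

Call $x$ \emph{clean} if no color in $\beta_x$ is excessive. Then each occurrence
color of $x$ has exactly two runs. The first ends before the critical step of the
first closing test, and the second serves the last item. Say that the color
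\emph{keeps its tail} if its first run ends before the tail begins to arrive. Such
a tail waits in the critical step of every passed test between the tail and the
last item of the color.

If all colors $o_i^+$ of a clean variable $x$ keep their tails, set $x$ to true.
Otherwise, the first run of some $o_l^+$ starts after the critical steps of all
tests $\test(mP+Y)$ in $\beta_x$, and its $P$ head items wait in each of them. In
the $i$-th such test, at most $mP+Y-P<mP$ items of $o_i^-$ can then wait. So every
$o_i^-$ has a run that ends before this critical step, and it keeps its tail. In
this case set $x$ to false. Set the variables that are not clean arbitrarily.

Call a group clean if all its variables are clean and all its clause tests are
passed. An excessive color prevents at most $d$ groups from being clean. Suppose
that the assignment violates clause $j$ in a clean group with first clause $j_0$.
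In the critical step of the test of clause $j$, the tails of its three false colors
wait. So does one tail for each occurrence in the clauses $j_0,\dots,j-1$. This
gives $3\sum_{j_0\le i<j}y_i+3y_j$ waiting items. But
\[
3\sum_{i<j_0}y_i=\frac{3h\,(y_j-1)}{4h-1}<y_j ,
\]
so Observation~\ref{obs:test} is contradicted. The assignment therefore violates
at most $dhE\le2dhz$ clauses. In the negative case of the gap problem we obtain
\begin{equation}\label{eq:gap}
\opt\ge44q\Bigl(1+\frac{\eta}{88dh}\Bigr).
\end{equation}

Taking $h=1$ proves (a). For (b), take $h=\lfloor\eta/(89d\eps)\rfloor$. By
\eqref{eq:gap}, a $(1+\eps)$-approximation with running time $O(n^a)$ solves the
gap problem in time $q^{O(1)}2^{aq\log_2(4h)/h}$. Hence
$a\ge\delta h/\log_2(4h)=\Omega(1/(\eps\log(1/\eps)))$.
\end{proof}

For $h=q$ the instance has polynomial length, and the proof gives the NP-hardness
theorem of~\cite{CMSS,AKM}.

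\section{The maximization variant}\label{sec:max}

The \emph{profit} of a schedule is the total weight of all items minus its cost,
where an item has the weight of its color.

\begin{theorem}
The maximization variant with arbitrary positive weights has a deterministic PTAS.
\end{theorem}

\begin{proof}
Let $\ell=1/\eps\ge4$ be an integer. If $\kappa<\ell^5$, we use the exact dynamic
program over buffer contents, which takes time $n^{O(k)}$. So let
$\kappa\ge\ell^5$.

List the items of each color in order of arrival. The optimal profit is the total
weight of the pairs of neighbors in these lists that an optimal timetable serves
in the same run, where a pair of color $c$ has weight $w(c)$. Cut each list after
every $\ell$-th item into \emph{groups}, trying all $\ell$ offsets. For some
offset, the pairs that are cut carry at most an $\eps$-fraction of the profit.

A \emph{pattern} $\pi$ for a group $G$ of color $c$ is a partition of $G$ into
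batches of consecutive items. Its profit is $f_\pi=w(c)(|G|-|\pi|)$. Its load
$b_\pi(t)\le\ell$ at $t\in\{1,\dots,n\}$ is the number of items $i\le t$ of $G$
whose batch has an item after $t$. The \emph{trivial} pattern consists of
singletons and has no load. Suppose we choose one pattern per group, with total
load at most $\kappa$ for every $t$. Serving each batch when its last item arrives
then gives a schedule whose profit is at least the sum of the $f_\pi$. Consider
the linear program
\begin{align*}
\text{maximize }\ &\sum_\pi f_\pi x_\pi\\
\text{subject to }\ &\sum_{\pi\text{ for }G}x_\pi\le1&&\text{for all groups }G,\\
&\sum_\pi b_\pi(t)\,x_\pi\le\kappa+\ell&&\text{for }t=1,\dots,n,\\
&x_\pi\ge0&&\text{for all }\pi.
\end{align*}
The runs of the optimal timetable induce a pattern for each group. An item counted
in the load at $t$ either waits when item $t$ arrives, or belongs to the single
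unfinished batch of the color of that step. So these patterns are feasible for
the LP, and its value is at least $1-\eps$ times the optimal profit.

Solve the LP. Each group independently selects $\pi$ with probability
$(1-3\eps)x_\pi$, and the trivial pattern with the remaining probability. For
$t\in G$, let $Z_t$ be the total load at $t$ of the patterns selected by the other
groups. We reset $G$ to the trivial pattern if $Z_t>\kappa-\ell$ for some
$t\in G$. Afterwards the total load can increase only at an item of a group that
was not reset, and there it is at most $\kappa$. The result is thus feasible.

We have $\mathbb{E}Z_t\le(1-3\eps)(\kappa+\ell)\le\kappa-\ell-\eps\kappa$ and
$\operatorname{Var}Z_t\le\ell\,\mathbb{E}Z_t\le\ell\kappa$. If $f_G$ denotes the
profit of the pattern selected by $G$, the final profit is at least
\[
\Phi=\sum_Gf_G\Bigl(1-\sum_{t\in G}\frac{(Z_t-\mathbb{E}Z_t)^2}{(\eps\kappa)^2}\Bigr).
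\]
For $t\in G$, the variables $f_G$ and $Z_t$ are independent. Hence
$\mathbb{E}\Phi\ge(1-\ell^4/\kappa)\sum_G\mathbb{E}f_G$, which is at least
$(1-\eps)^2(1-3\eps)\ge1-5\eps$ times the optimal profit. Finally, $\Phi$ expands
into polynomially many terms that each depend on at most three groups. So the
method of conditional expectations finds a selection with $\Phi\ge\mathbb{E}\Phi$
in polynomial time.
\end{proof}

\section{Open problems}\label{sec:open}

The main remaining question is whether the minimization problem has a PTAS for all
buffer sizes. Theorem~\ref{thm:main} makes a negative answer by APX-hardness
unlikely, and Theorem~\ref{thm:hard} shows that, under Gap-ETH, the exponent of a
PTAS would have to grow almost linearly in $1/\eps$. Our scheme is not polynomial
because it stores polylogarithmically many times and counters. For unsplittable
flow on a path, the step from a quasi-polynomial scheme to a PTAS was taken
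in~\cite{GMW}.

Two smaller steps would also be of interest. One is a running time of
$2^{(\log n/\eps)^{O(1)}}$. The other is a constant factor approximation in
polynomial time for non-uniform costs.

\end{document}
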